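\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{a4}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\geq{\geqslant}
\def\leq{\leqslant}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Bad}{\operatorname{Bad}}

\begin{document}

\title[Limits of nodal surfaces in mixed characteristic]
{Limits of nodal surfaces in mixed characteristic and regular
components of Severi varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth complex projective threefold, $L$ an ample line bundle, and $\gamma$ the dimension of the group of automorphisms of $X$ preserving $L$. We prove that, for all large $d$, the Severi variety of $\delta$--nodal surfaces in $|dL|$ has a regular component if and only if $\delta\leq\dim|dL|-\gamma$. The extremal surfaces are obtained by deforming to characteristic zero a reducible surface in characteristic $p$, whose components form a rigid arrangement that does not lift modulo $p^2$. As applications we find the exact range for surfaces of large degree $d$ in $\PP^3$, namely $\delta\leq\binom{d+3}3-16$, and on every smooth hypersurface of $\PP^4$.
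\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth irreducible complex projective threefold and $L$ a line bundle on it. The Severi variety $V^{X,|L|}_\delta$ parametrizes the surfaces in $|L|$ with $\delta$ nodes and no other singularity. A component of it is \emph{regular} if it is generically smooth of codimension $\delta$ in $|L|$. Equivalently, the nodes of its general member impose independent conditions on $|L|$. Ciliberto and Galati ask for the largest $\delta$ for which a regular component exists \cite[Problem 4.3]{CG}.

By deforming reducible surfaces with $T_1$ singularities, they find regular components for $\delta\leq\binom{d-1}2$ in degree $d$ in $\PP^3$, and for $\delta\leq\binom{d+3}3-\binom{d-h+1}3-1$ on a general hypersurface of degree $h$ in $\PP^4$ \cite[Theorems 4.6 and 4.9]{CG}. In $\PP^3$, Kloosterman \cite{Kl} has since reached $(\lfloor d/3\rfloor+1)^3$ nodes for all $d\geq4$. The best published result we know for large $d$ is older: by patchworking, Shustin and Westenberger \cite{SW,We} reach $d^3/6-O(d^2)$ nodes in $\PP^3$. For very ample systems on arbitrary varieties, Greuel, Lossen and Shustin \cite[\S7.2]{GLS} pose the problem of reaching every $\delta\leq\dim|L|$.

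We determine the exact answer for large multiples of any ample line bundle.

\begin{theorem}\label{thm:main}
Let $L$ be ample, and let $\gamma$ be the dimension of the group of automorphisms $\varphi$ of $X$ with $\varphi^*L\simeq L$. There is an integer $d_0$ such that, for all $d\geq d_0$, the Severi variety $V^{X,|dL|}_\delta$ has a regular component if and only if
$$0\leq\delta\leq\dim|dL|-\gamma .$$
\end{theorem}

A surface attaining the bound has no moduli in $X$. This is an obstacle to the usual degeneration arguments, in which the parameter of the degeneration survives as a modulus. We replace that parameter by a prime number $p$, and look for a surface with equation
$$\textstyle\prod_i\ell_i+p^2G=0$$
over a $p$--adic field. The surfaces $\ell_i=0$ have, modulo $p$, quadruple points which cannot all be lifted. This failure fixes the scale of $G$ and accounts for the last node.

In Section \ref{sec:local} we study the two local models we need. Section \ref{sec:def} contains the deformation result, Theorem \ref{thm:def}, which produces a nodal surface from a rigid, non--liftable arrangement and an admissible section $G$. The arrangement is constructed in Section \ref{sec:arr} and the section in Section \ref{sec:G}, in both cases by random choices. In Section \ref{sec:appl} we prove Theorem \ref{thm:main} and apply it to $\PP^3$ and to hypersurfaces in $\PP^4$. We do not compute $d_0$, and we do not treat higher dimensions.

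Some ingredients have a history. Obtaining nodes from special points of a reducible limit, and reading regularity on the limit, is the approach of \cite{CG}, where it is traced back to B.~Segre. Our local models are Cayley's cubic and the quartic symmetroids. Encoding arithmetic in incidences goes back to von Staudt, and is the basis of Mn\"ev's universality theorem and of \cite{Va}. Cynk and van Straten \cite{CvS} used an extra quadruple point of a plane arrangement modulo $p$ to construct non--liftable Calabi--Yau threefolds.

\medskip
{\bf Notation}: a node is an $A_1$ singularity. Line bundles are often written additively.

\section{Two local models}\label{sec:local}

In this section the ground field is algebraically closed, of characteristic zero or sufficiently large, and $\lambda$ denotes a polynomial of degree at most $1$ in $\xi_1,\xi_2,\xi_3$. When the equation of a nodal surface is perturbed, each node continues as a non--degenerate critical point, and the differential of the critical value is evaluation at the node. So the critical values of four non--coplanar nodes have independent differentials with respect to $\lambda$.

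\subsection{The cubic model}

\begin{lemma}\label{lem:cubic}
Let $Q$ be a quadratic form in $\xi_1,\xi_2,\xi_3$ in which the coefficients $b_i$ of the squares are non--zero. For a suitable $\lambda$, the affine surface $\xi_1\xi_2\xi_3+Q+\lambda=0$ has four non--coplanar nodes and no other singularity.
\end{lemma}

\begin{proof}
A translation removes the mixed terms of $Q$. The singular points of $\xi_1\xi_2\xi_3+\sum b_i\xi_i^2=4b_1b_2b_3$ are given by $b_i\xi_i^2=4b_1b_2b_3$ and $\xi_1\xi_2\xi_3=-8b_1b_2b_3$. They differ by even changes of sign, and the Hessian at each of them is $-32b_1b_2b_3$.
\end{proof}

\subsection{The quartic model}
Let $\tau$ be a scalar and put $\xi_4=\tau-\xi_1-\xi_2-\xi_3$. Taking $\tau=0$, a quadratic form $Q$ in $\xi_1,\xi_2,\xi_3$ can be written uniquely as $\sum_{i<j}q_{ij}\xi_{i'}\xi_{j'}$, where $\{i,j,i',j'\}=\{1,2,3,4\}$. The coefficient $q_{ij}$ gives the restriction of $Q$ to the line $\xi_i=\xi_j=0$. We consider the affine surfaces
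\begin{equation}\label{eq:quartic}
\xi_1\xi_2\xi_3\xi_4+Q+\lambda=0 .
\end{equation}

\begin{lemma}\label{lem:quartic}
There is a non--zero homogeneous polynomial $\mathcal D\in\ZZ[q_{ij}]$ such that the following holds if $\mathcal D(Q)\neq0$.
\begin{enumerate}
\item[(i)] For every $\tau$ there is a $\lambda$ such that \eqref{eq:quartic} has four non--coplanar nodes and no other singularity.
\item[(ii)] For every choice of roots $M_{ij}=\sqrt{-q_{ij}}$, the number $\tau^*=-2\sum_{i<j}M_{ij}$ is non--zero. For $\tau=\tau^*$ there is a $\lambda$ such that \eqref{eq:quartic} has five nodes and no other singularity, and the five critical values have independent differentials with respect to $(\lambda,\tau)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M(\xi)$ be the symmetric matrix with diagonal entries $\xi_i$ and off--diagonal entries $M_{ij}$. On the hyperplane $\sum\xi_i=\tau$, the equation $\det M(\xi)=0$ has the form \eqref{eq:quartic}. We find its singular points when the $M_{ij}$ are general. For $\{j,k,l\}=\{2,3,4\}$ put $\pi_j=M_{1j}M_{kl}$. The $\pi_j$ are distinct, so $M(\xi)$ never has rank $1$.

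\emph{Rank $2$.} The minor with rows $1,j,k$ and columns $1,j,l$ gives $(\xi_1-t_j)(\xi_j-\beta_j)=\alpha_j$, where
$$t_j=\frac{M_{12}M_{13}M_{14}}{\pi_j},\qquad \beta_j=\frac{M_{jk}M_{jl}}{M_{kl}},\qquad \alpha_j=\frac{(\pi_j-\pi_k)(\pi_j-\pi_l)}{M_{kl}^2}.$$
These three equations define an affine rational normal quartic in $\mathbb A^4$. It is the scheme of matrices of rank $2$, because for general $\xi_1$ one can choose $\xi_2,\xi_3,\xi_4$ so that the Schur complement of the entry $\xi_1$ has rank $1$. On this curve the trace is the function of degree four
$$\phi(\xi_1)=\xi_1+\sum_{j=2}^4\Big(\beta_j+\frac{\alpha_j}{\xi_1-t_j}\Big).$$
If $\tau$ is none of its six critical values, the hyperplane meets the curve transversally at four points, which are not coplanar. They are nodes: near such a point the determinant is a unit times that of a symmetric $2\times2$ matrix whose entries generate the ideal of the curve.

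\emph{Rank $3$.} If $\epsilon$ spans the kernel, the gradient of the determinant is a non--zero multiple of $(\epsilon_i^2)$. So the point is singular on the hyperplane section if and only if we can take $\epsilon\in\{\pm1\}^4$. Each of the eight vectors $\pm\epsilon$ determines one point, with trace $\tau_\epsilon=-2\sum_{i<j}\epsilon_i\epsilon_jM_{ij}$. For $\epsilon=(1,1,1,1)$ the trace is $\tau^*$, and $M(\xi)$ restricts to an invertible operator $M_0$ of $\epsilon^\perp$. For a displacement $y$ with $\sum y_i=0$, the quadratic part of the determinant is a non--zero multiple of $y^tM_0^{-1}y$. So this point is a node. If $\tau$ moves and the equation remains $\det M(\xi)$, its critical value has non--zero derivative, while those of the nodes of rank $2$ remain zero.

Let $\Bad(M)$ be the list formed by the six critical values and the eight $\tau_\epsilon$. The roots $-M_{ij}$ give the same $Q$, and $\Bad(-M)=-\Bad(M)$. Hence (i) and (ii) hold as soon as $\Bad(M)$ and $-\Bad(M)$ are disjoint and $\tau^*$ occurs only once in $\Bad(M)$. These conditions are the non--vanishing of resultants. It suffices to satisfy them for one complex $M$, since we can then clear denominators and multiply over all changes of sign to get $\mathcal D$.

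Take $M_{ij}=m_im_j+\varepsilon n_{ij}$ with $m_i,n_{ij}$ general, and let $\varepsilon\to0$. Then $t_j=m_1^2+\varepsilon t_j'$, $\alpha_j=\varepsilon^2\alpha'_j$ and $\beta_j\to m_j^2$, where the $t'_j$ have distinct limits and the $\alpha'_j$ have non--zero limits. Substituting $\xi_1=m_1^2+\varepsilon s$, one sees that all critical values of $\phi$ tend to $\sum m_i^2$. Moreover $\tau_\epsilon\to\sum m_i^2-(\sum\epsilon_im_i)^2$. These nine limits are distinct. No two of them, equal or not, add up to zero, because $2\sum m_i^2$ is not a sum of two squares of linear forms.
\end{proof}

\section{Deformations of arrangements to nodal surfaces}\label{sec:def}

\subsection{Set up}\label{ssec:setup}
Let $X,L,\gamma$ be as in Theorem \ref{thm:main}. Fix $A=aL$, with $a\geq10$ so large that $A\pm K_X$ are ample, $A$ separates all subschemes of length at most $500$, and $H^i(X,tL)=0$ for $i>0$ and $t\geq a$. Embed $X$ in $\PP^N$ by $|A|$. Fix $b_0\geq6a$ such that, for $b\geq b_0$, the bundle $bL$ is very ample and $H^0(\mathcal N_{X|\PP^N}(-bL))=0$. Write
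$$d=ma+b,\qquad m\text{ even},\quad b_0\leq b<b_0+2a .$$
There are finitely many values of $b$, so we fix one and let $m$ be large. Put $B=bL$ and $\cL=dL$, and fix a smooth surface $S_\infty\in|B|$.

These data have a smooth model over a finitely generated subring $\mathfrak o\subset\mathbb C$. After localizing, $\mathfrak o$ is \'etale over a polynomial ring over $\ZZ$ and the Picard scheme is smooth along the zero section. We may also assume that on every fibre the properties above hold, that $H^i(-A)=H^i(-2A)=0$ for $i\leq2$, and that the vector fields preserving $L$ to first order form a space of dimension $\gamma$.

There is a homomorphism from $\mathfrak o$ to a number field. By the prime ideal theorem, for every large $x$ this field has a prime of degree one over some $p\in[x,2x]$, whence a homomorphism $\mathfrak o\to\FF_p$. Lifting the \'etale coordinates to algebraically independent elements, we get an embedding $\mathfrak o\subset\ZZ_p$ (cf.\ \cite{Ca}). We take
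\begin{equation}\label{eq:p}
m^{C+1}\leq p\leq2m^{C+1},
\end{equation}
where the constant $C$ will be fixed at the end of Section \ref{sec:G}. Let $k=\overline{\FF}_p$, let $\Lambda$ be its ring of Witt vectors, and let $\cX\to\operatorname{Spec}\Lambda$ be the resulting family. Its special fibre $X_0$ is defined over $\FF_p$.

\begin{definition}
An \emph{arrangement} is a collection of smooth surfaces $S_i=\{\ell_i=0\}\subset X_0$, each in $|A|$ or $|B|$, with sum in $|\cL|$, such that any two or three meet transversally and no five have a common point. Its \emph{vertices} are the triple and quadruple points. We put $\Gamma_{ij}=S_i\cap S_j$ and $Z=\bigcup\Gamma_{ij}$.

Let $R$ be $k[\varepsilon]/(\varepsilon^2)$ or $\Lambda/p^2$. An \emph{equisingular deformation} over $R$ consists of liftings of the $S_i$ to relative divisors of $\cX_R$, with sum in $|\cL|$, such that each quadruple point lifts to an $R$--point of its four surfaces. The arrangement is \emph{rigid} if these deformations over $k[\varepsilon]/(\varepsilon^2)$ form a space of dimension at most $\gamma$. It is \emph{non--liftable} if there is none over $\Lambda/p^2$.
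\end{definition}

A function vanishing on $Z$ restricts on each $S_i$ to a multiple of $\prod_{j\neq i}\ell_j$. Hence these products generate $I_Z$, and there is an exact sequence
\begin{equation}\label{eq:IZ}
0\to\cO_{X_0}\to\cL\otimes I_Z\to\textstyle\bigoplus_i\cO_{S_i}(S_i)\to0 .
\end{equation}

\begin{definition}
A section $G\in H^0(X_0,\cL)$ is \emph{admissible} if one can assign to each vertex $v$ an integer $\mu(v)\in\{0,1,2\}$, equal to $2$ at the quadruple points, so that:
\begin{enumerate}
\item[(G1)] the map $H^0(\cL)\to\bigoplus_v\cL/\fm_v^{\mu(v)}\cL$ is surjective, with kernel $kG\oplus H^0(\cL\otimes I_Z)$;
\item[(G2)] on every $\Gamma_{ij}$, the section $G$ has order exactly $\mu(v)$ at each vertex $v$, and its other zeros are simple;
\item[(G3)] at each quadruple point, the quadratic part $Q$ of $G$ satisfies $\mathcal D(Q)\neq0$, when it is written in terms of local equations of the four surfaces with sum zero.
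\end{enumerate}
\end{definition}

\subsection{The deformation theorem}

\begin{theorem}\label{thm:def}
Suppose that $X_0$ carries a rigid, non--liftable arrangement with an admissible section. Then the generic fibre of $\cX$ contains a nodal surface in $|\cL|$ whose nodes impose independent conditions on $|\cL|$ and are at least $\dim|\cL|-\gamma$ in number.
\end{theorem}

\begin{proof}
{\bf \em Step 1: the parameters.} Since $H^1(\cO_{X_0}(S_i))=0$ and the Picard scheme is smooth, the tuples of divisors with sum in $|\cL|$ form a scheme which is smooth over $\Lambda$ at $(S_i)$. By \eqref{eq:IZ} its relative dimension is $\nu=h^0(\cL\otimes I_Z)-1$. Let $t=(t_1,\dots,t_\nu)$ be formal coordinates and $\Phi(t)$ an equation of the sum. Let $c$ be the dimension of the target in (G1), so that $c=h^0(\cL)-\nu-2$. Choose a free submodule $V\subset H^0(\cX,\cL)$ of rank $c+1$ which reduces to a complement of $H^0(\cL\otimes I_Z)$ containing $G$. We consider
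$$F=\Phi(pt)+p^2\tilde G,\qquad t\in\Lambda^\nu,\quad\tilde G\in V .$$

Near a point of $X_0$ lying on $r$ of the surfaces, up to a unit,
$$F=x_1\cdots x_r+p^2\psi(x_1,x_2,x_3),$$
where $x_1,x_2,x_3$ are formal coordinates and $\psi$ is a local expression of $\tilde G$. At a quadruple point $v$ we multiply the coordinates by units so that $x_4=p\tau_v(t)-x_1-x_2-x_3$. Modulo $p$, the vector $(\tau_v(t))_v$ has the form $o+\tau'(t)$ with $\tau'$ linear. Rigidity says that $\dim\ker\tau'\leq\gamma$, and non--liftability gives $o\notin\operatorname{im}\tau'$.

Choose a set $\mathcal B$ of quadruple points such that $\operatorname{im}\tau'\oplus ko$ projects isomorphically onto $k^{\mathcal B}$. Let $\beta$ be the linear form on $k^{\mathcal B}$ which vanishes on $\operatorname{im}\tau'$ and has $\beta(o)=1$. For $v\in\mathcal B$ let $\tau_v^*\neq0$ be given by Lemma \ref{lem:quartic}(ii) for the quadratic part of $G$. By changing the signs of the roots at one point we can assume $\beta(\tau^*)\neq0$. By rescaling $G$ we can assume $\beta(\tau^*)=1$. Then there is a $t^0\in k^\nu$ with $\tau_v(t^0)=\tau^*_v$ for all $v\in\mathcal B$. From now on $(t,\tilde G)$ ranges over the liftings of $(t^0,G)$.

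\smallskip
{\bf \em Step 2: local equations.} The geometric points of the generic fibre which specialize to a given point of $X_0$ form the polydisc $|x_i|<1$. We examine $F=0$ in each polydisc.

It is smooth if $r\leq1$. If $r=2$ and $G$ has a simple zero on the double curve, then $\partial_3F\neq0$. If $r=2,3$ and $G$ does not vanish, a singular point would satisfy $\psi=x_1\partial_1\psi$, which is impossible since $|\psi|=1$. There remain the vertices with $\mu>0$.

Let $\mu(v)=1$. Then $|\partial_i\psi|=1$, so at a critical point of $F$ all the $x_i$ have absolute value $|p|$. With $x=p\xi$ the critical point equations become $\xi_j\xi_l=-\partial_i\psi(p\xi)$, for $\{i,j,l\}=\{1,2,3\}$. Modulo $p$ they have two simple, opposite solutions. So $F$ has two critical points, both non--degenerate. The critical values are $p^2\psi(0)-2p^3\xi_1\xi_2\xi_3$ modulo $p^4$, hence distinct. We impose that the first of them, divided by $p^2$, vanishes. This equation reduces to $\psi(0)=0$ modulo $p$, and it gives exactly one node.

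Let $\mu(v)=2$. Put $\pi=p^2$ if $r=3$ and $\pi=p$ if $r=4$. Decompose $\psi=\psi_0+\psi_1+\psi_{\geq2}$ by degree. If $\psi_0=\pi^2\lambda_0$, $\psi_1=\pi\lambda_1$ and $x=\pi\xi$, then
\begin{equation}\label{eq:resc}
\pi^{-r}F=\xi_1\cdots\xi_r+\pi^{-2}\psi_{\geq2}(\pi\xi)+\lambda_1(\xi)+\lambda_0 ,
\end{equation}
where $\sum\xi_i=\tau_v$ if $r=4$. This reduces to a model of Section \ref{sec:local}. We use Lemma \ref{lem:cubic} if $r=3$, Lemma \ref{lem:quartic}(ii) if $v\in\mathcal B$, and Lemma \ref{lem:quartic}(i) with $\tau=\tau_v(t^0)$ otherwise. Regard $\lambda_0,\lambda_1$ in \eqref{eq:resc} as unknowns, together with $\tau_v$ if $v\in\mathcal B$. The implicit function theorem gives values $\lambda_0^*,\lambda_1^*$ (and $\tau_v^*$) for which all the nodes of the model persist. They are power series over $\Lambda$ in the parameters. We impose the four or five equations
\begin{equation}\label{eq:cond}
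\psi_0=\pi^2\lambda_0^*,\qquad\psi_1=\pi\lambda_1^*,\qquad\text{and}\quad\tau_v=\tau_v^*\ \text{ if }v\in\mathcal B .
\end{equation}
Then the singular points with $\max|x_i|\leq|\pi|$ are exactly four, respectively five, nodes.

Suppose there is a singular point with $\rho=\max|x_i|>|\pi|$. There $|\psi|\leq\rho^2$ and the derivatives of $\psi$ are bounded by $\rho$.

If $r=3$, say $|x_1|=\rho$. The equations $\partial_2F=\partial_3F=0$ give $|x_2|,|x_3|\leq|p|^2$. By (G2) we get $|\partial_1\psi|=\rho$. Then $\partial_1F=0$ gives $|p|^2\rho\leq|p|^4$, a contradiction.

If $r=4$, we may assume $|x_1|\leq|x_2|\leq|x_3|=|x_4|=\rho$. From $F=0$ we get $|x_1x_2|\leq|p|^2$, so $|x_1|<\rho$. The derivative of $x_1x_2x_3x_4$ along $\partial_1-\partial_4$ is $x_2x_3(x_4-x_1)$, whence $|x_2|\leq|p|^2/\rho<\rho$. Its derivative along $\partial_3-\partial_4$ is therefore bounded by $|p|^4/\rho$. By (G2), that of $p^2\psi$ has absolute value $|p|^2\rho$, which is larger. This is again a contradiction.

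\smallskip
{\bf \em Step 3: solving the equations.} We have one equation for each node, and their number is
$$c+|\mathcal B|=h^0(\cL)-\nu-2+\operatorname{rank}\tau'+1\geq\dim|\cL|-\gamma .$$
Modulo $p$ they hold at $(t^0,G)$. The first $c$ reduce to the linear conditions in (G1), which are independent and define the line $kG$ in $V/pV$. Along this line the reduction of $\tau^*$ is homogeneous of degree $1/2$. So the differential of the other equations sends $(\dot t,\dot sG)$ to $\tau'(\dot t)-\dot s\tau^*/2\in k^{\mathcal B}$. It is surjective, because $\beta(\tau^*)=1$.

By Hensel's lemma there is a solution over $\Lambda$, at which the differentials of the equations are independent. By Step 2 they span, over the fraction field, the same space as the differentials of the critical values. The latter are evaluations at the nodes of the variation of $F$. Thus the nodes impose independent conditions.
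\end{proof}

\section{A rigid and non--liftable arrangement}\label{sec:arr}

\subsection{Random points}
We construct $m$ surfaces in $|A|$ at random. From now on, ``bounded'' and $O(\cdot)$ refer to constants independent of $m$ and $p$. An event is \emph{almost sure} if it fails with probability $O(1/p)$. We shall use at most $m^C$ such events. By \eqref{eq:p}, they hold simultaneously with probability tending to $1$.

A random point of an irreducible variety over $k$ is \emph{spread} if it almost surely avoids any given proper closed subset of bounded degree. It is spread \emph{given} some data if this holds conditionally, for almost all values of the data. A uniform point of $\FF_p^n$ is spread. So is a uniform point of $S_\infty(\FF_p)$, because this set has $p^2+O(p^{3/2})$ elements \cite{LW} and a curve of bounded degree has $O(p)$. If $\xi$ is spread and $\eta$ is spread given $\xi$, then $(\xi,\eta)$ is spread. Dominant rational maps of bounded degree preserve the property. All varieties and maps to which we apply these remarks depend on boundedly many sections of $A$, so their degrees are bounded.

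Choices, such as that of a point common to three surfaces, are made by a fixed rule which depends only on the objects concerned. Constructions which make sense almost surely are completed arbitrarily in the remaining cases.

\subsection{Configurations of points}
Let $e_0,\dots,e_N$ be the standard basis. A \emph{configuration} is a set of triples of distinct collinear points of $\PP^N(\FF_p)$ which contains the triples $[e_0],[e_i],[e_0+e_i]$ and is connected through common points. A \emph{realization} over $R$ lifts its points to $\PP^N(R)$ so that the triples remain collinear. After a change of coordinates which is trivial over $k$, it is \emph{normalized}, that is, $[e_0],[e_i],[e_0+e_i]$ have their obvious liftings. The next lemma is a form of von Staudt's construction.

\begin{lemma}\label{lem:staudt}
Every point $[1:c]\neq[e_0]$ of $\PP^N(\FF_p)$ belongs to a configuration of $O(\log p)$ triples which has no realization over $\Lambda/p^2$, and whose only normalized realization over $k[\varepsilon]/(\varepsilon^2)$ is constant.
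\end{lemma}

\begin{proof}
Call an integer vector $u\not\equiv0\bmod p$ \emph{fixed} if its reduction is a point of the configuration, lifted to $[u]$ by every normalized realization. Call $u\in\ZZ e_1+\dots+\ZZ e_N$ \emph{marked} if $u$ and $e_0+u$ are fixed. The vectors $e_1,\dots,e_N$ are marked. If $u,v$ are marked and independent modulo $p$, we mark $u\pm v$ by adding the triples which express
\begin{align*}
[e_0+u+v]&=\langle e_0+u,v\rangle\cap\langle e_0+v,u\rangle,&[u+v]&=\langle e_0,e_0+u+v\rangle\cap\langle u,v\rangle,\\
[u-v]&=\langle e_0+u,e_0+v\rangle\cap\langle u,v\rangle,&[e_0+u-v]&=\langle e_0+u,v\rangle\cap\langle e_0,u-v\rangle .
\end{align*}
If $u,v$ are dependent modulo $p$ and $u+v\not\equiv0$, we mark $u+v$ as $((u+e_i)+v)-e_i$ for a suitable $i$. By doubling and adding, we mark a lifting of $c$ in $O(\log p)$ steps. In the same way we mark $(e_2+e_1)+(p-1)e_1$. Then $[e_2+pe_1]=[e_2]$ in $\PP^N(R)$, so $p=0$ in $R$. All points are lifted to integer points, which are constant over $k[\varepsilon]/(\varepsilon^2)$.
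\end{proof}

\subsection{The construction}
Put $E=H^0(X_0,A)$. Choose uniformly a basis of $E$ over $\FF_p$, and independently $\lceil m^{0.95}\rceil$ \emph{seeds}. A seed consists of a uniform point $y\in S_\infty(\FF_p)$ and four rational sections: $s_1,s_2,s_3$ are independent and uniform among those vanishing at $y$, and $s_4$ is uniform in $E(\FF_p)$. The four sections of each seed define surfaces of the arrangement. The other surfaces come in \emph{cells} of two kinds, each \emph{owned} by a seed.

For each seed, apply Lemma \ref{lem:staudt} to the six points $[s_i+s_j]$ of $|A|$, in the chosen basis. By repetitions, make the number of triples equal to a number $O(\log p)$ fixed in advance. Each triple can be written $[u],[v],[u+v]$. It gives rise to two cells of the form
$$\{\sigma,\ \sigma+u,\ \sigma+u+v\},$$
called \emph{triangles}. So far we have an even number $O(m^{0.95}\log m)$ of sections. We reach $m$ by adding cells $\{\sigma,\sigma+u\}$, called \emph{pairs}. They are distributed evenly among the seeds, and $u$ is the section $s_1+s_4$ of the owner.

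It remains to define the section $\sigma$ of each cell. We assign to the cell $N+1$ triples of seeds, its \emph{anchors}. The owner and these $3N+3$ seeds form the \emph{support} of the cell and of its surfaces. The support of a surface of a seed is that seed. We make this assignment in advance, so that the bipartite graph joining cells to their supports has no cycle of length at most $10$ (and no double edge), and each seed has degree $O(m^{0.05})$. This is done greedily, starting with the edges to the owners. At each step $O(m^{0.2})$ seeds are within distance $9$ of a given cell, while half of the seeds have degree at most twice the final average.

Let $x_i$, for $0\leq i\leq N$, be a common zero of the three sections $s_4$ in the $i$--th anchor. We define $\sigma$ by
\begin{equation}\label{eq:sigma}
(\sigma+u)(x_0)=\sigma(x_1)=\dots=\sigma(x_N)=0 .
\end{equation}
Almost surely the $x_i$ impose independent conditions on $E$, and $\sigma(x_0)\neq0$.

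Two of the $m$ surfaces are \emph{joined} if neither belongs to a pair, or if they are connected by a chain of at most three steps between surfaces with intersecting supports. This graph does not depend on the random choices, and its degrees are at most $m^{0.96}$.

\begin{lemma}\label{lem:spread}
\begin{enumerate}
\item[(i)] The section $\sigma$ of a cell is spread in $E$ given the basis, the owner, and any set of seeds containing no whole anchor of the cell. Each of the $m$ sections is spread given the basis and the seeds outside its support.
\item[(ii)] For a triangle and a section $s$ of any seed, $(\sigma,u,v,s)$ is spread in $E^4$.
\item[(iii)] Any three of the $m$ sections are spread in $E^3$, unless they are the sections $s_1,s_2,s_3$ of a seed.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Condition on two seeds of each anchor, including the given ones. They define curves $Y_i$, and $(x_i)$ is spread in $\prod Y_i$. For general $Y_i$ the map $\prod Y_i\dashrightarrow E$ defined by \eqref{eq:sigma} is dominant. Indeed, given a general $\sigma$, the curves $Y_1,\dots,Y_N$ meet $\{\sigma=0\}$ at general points, and $Y_0$ meets $\{\sigma+u=0\}$ at a point where $\sigma\neq0$. These $N+1$ points are independent and give back $\sigma$. The second assertion follows for cells, and it is clear for seeds.

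(ii) By (i) it suffices to treat $(u,v,s)$. Let $s'=s_i+s_j$ be the section whose configuration contains the triple. If $s$ belongs to the same seed, then, given $y$, the pair $(s',s)$ is uniform subject to the vanishing at $y$ of $c\leq2$ fixed independent combinations of $s'$ and $s$. Almost surely these cut $S_\infty$ in codimension $c$, hence in $O(p^{2-c})$ rational points. So, outside an event of probability $O(1/p)$, the law of $(s',s)$ is bounded by a constant times the uniform law. The same holds if $s$ belongs to another seed. We may therefore assume $(s',s)$ uniform. Then the coordinates of $s'$ are independent of the basis and of $s$. Given these coordinates, $(u,v)$ is a uniform pair of linearly independent vectors.

(iii) Distinct cells share at most one seed. So if a cell contributes exactly one of the three sections, (i) applies to it given the others, and we can discard it. What is left is covered by (ii), by its obvious analogue for pairs, or consists of sections of seeds.
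\end{proof}

\subsection{Properties of the arrangement}

\begin{proposition}\label{prop:arr}
With probability tending to $1$, the $m$ surfaces and $S_\infty$ form a rigid, non--liftable arrangement such that:
\begin{enumerate}
\item[(a)] the quadruple points on $S_\infty$ are the points $y$ of the seeds;
\item[(b)] the surfaces other than $S_\infty$ through a quadruple point are pairwise joined.
\end{enumerate}
\end{proposition}

\begin{proof}
{\bf \em Step 1: general position.} Transversality and (a) follow from Lemma \ref{lem:spread}(iii) and Bertini's theorem, applied also to the sections through $y$. In particular no five surfaces meet on $S_\infty$.

Take five of the $m$ surfaces. We show that almost surely they have no common point. Call a cell contributing to them \emph{blocked} if one of its anchors is covered by the supports of those of the five which lie outside the cell. If an unblocked cell contributes one or two surfaces, one of these is spread given three others, and avoids their finite intersection. If a cell contributes three, a fourth surface either lies in a cell of the preceding kind, or belongs to a seed, and then Lemma \ref{lem:spread}(ii) applies.

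So assume that each contributing cell is blocked and contributes at most two surfaces. In the bipartite graph, keep these cells, the contributing seeds, and the seeds adjacent to two of these cells. We get a forest in which cells have degree at least $3$ and leaves are contributing seeds. Two cells would require four leaves, hence six surfaces. So there is at most one cell. Four sections of seeds almost surely have no common zero. The last case is that of two surfaces of the cell and three from the seeds of one anchor. These three are spread given the basis and the owner, so they have no common zero with the difference of the two sections of the cell.

For (b), take four of the $m$ surfaces which are not pairwise joined. One belongs to a pair, and they split into two groups with disjoint supports. If one group is a single surface, it is spread given the others. If both have two elements, the one containing a surface of a pair is spread in $E^2$ given the other, by Lemma \ref{lem:spread}(i). In both cases there is no common point.

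\smallskip
{\bf \em Step 2: linear relations deform.} Consider an equisingular deformation $(\tilde S_i)$ over $R$. Suppose that $\ell_1+\dots+\ell_4=0$ for suitable equations of four surfaces. We claim that $\tilde S_1,\dots,\tilde S_4$ are defined by sections of one line bundle, with sum zero.

Since $H^1(A)=0$, the $\ell_i$ lift to sections of $\cO(\tilde S_4)$ with sum zero, the last one defining $\tilde S_4$. For $i\leq3$, the divisor $\tilde S_i$ differs from this lifting by an element $\eta_i\in H^0(S_i,A)$. All points of $\Sigma=S_1\cap S_2\cap S_3$ are quadruple, so $\sum\eta_i=0$ on $\Sigma$. By the Koszul complex, the kernel of $(\ell_1,\ell_2,\ell_3):\cO^3\to I_\Sigma(A)$ has no $H^1$. Thus this map is injective on $H^1$ and surjective on $H^0$. Injectivity shows that the classes of the $\eta_i$ in $H^1(\cO)$ vanish, so the $\eta_i$ extend to $X_0$. Surjectivity shows that the extensions can be chosen with sum zero. This proves the claim.

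\smallskip
{\bf \em Step 3: the configurations deform.} Two sections of the same cell or seed span a line of $|A|$, which we call a \emph{side}. It carries a point of the configurations: $[u]$, $[v]$, $[u+v]$ or $[s_i+s_j]$. Each such point is carried by at least two sides, and Step 2 applies to any two sides carrying the same point. By connectedness, all $m$ deformed surfaces are defined by sections of one line bundle $\tilde A$.

The deformed sides carrying a given point meet pairwise in the projective space of $H^0(\tilde A)$. No three are coplanar over $k$, since six surfaces would then have a common point. So they all pass through one $R$--point. For each triple of a configuration, the three $R$--points lie in the planes of its two triangles. These planes are distinct over $k$ for the same reason, so the points are collinear. We have obtained a realization over $R$, and Lemma \ref{lem:staudt} shows that the arrangement is non--liftable.

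\smallskip
{\bf \em Step 4: rigidity.} Let $R=k[\varepsilon]/(\varepsilon^2)$. In a suitable basis of $H^0(\tilde A)$ the realization is constant. The plane spanned by three sections of a seed is also spanned by their three pairwise sums, so it is constant. Hence all points $[s_i]$ are constant.

This basis defines a deformation of the embedding $X_0\subset\PP^N$, in which the surfaces of the seeds are cut by constant hyperplanes. The image of $\tilde S_\infty$ gives a section $\eta$ of $\mathcal N_{S_\infty|\PP^N}$. For each seed, the combination of $s_1,s_2,s_3$ tangent to $S_\infty$ at $y$ is a conormal vector. It kills $\eta(y)$, because the quadruple point $y$ deforms. These vectors are independent spread points of the projectivized conormal bundle, so boundedly many of them almost surely force $\eta=0$. The normal field of the deformation of $X_0$ then vanishes on $S_\infty$, hence everywhere, by the choice of $b_0$.

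Thus, after acting by a vector field $\theta$ of $X_0$, the embedding, $S_\infty$ and the surfaces of the seeds are constant. So are the quadruple points $x_i$ of each cell. By \eqref{eq:sigma}, $[\sigma]$ is constant. So is $[\sigma+u]$, which lies on the line through $[\sigma]$ and $[u]$ and vanishes at $x_0$. The third point of a triangle lies on two constant lines. Therefore the deformation is induced by $\theta$. This field preserves $dL$, hence $L$, since $p>d$. Such fields form a space of dimension $\gamma$.
\end{proof}

\section{An admissible section}\label{sec:G}

\subsection{Numbering the surfaces}
Put $n=\lfloor m^{0.01}\rfloor$. By a theorem of Sauer and Spencer \cite{SS}, two graphs on $m$ vertices whose maximal degrees satisfy $2\Delta_1\Delta_2<m$ can be superposed with no common edge. So we can index the $m$ surfaces by $\ZZ/m$ in such a way that indices at distance at most $20n$ are never joined. Let $[i]$ be the set of indices at distance at most $5n$ from $i$.

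For $\Gamma=\Gamma_{ij}$ with $i,j\in\ZZ/m$, put $L_\Gamma=(2A+B)|_\Gamma$ and $W_\Gamma=H^0(L_\Gamma)$. The genus $g$ of $\Gamma$ satisfies $A^3<2g-2<3A^3$. Hence $L_\Gamma$ is non--special and $w=\dim W_\Gamma\geq2g+500$. For $\Gamma=\Gamma_{j\infty}$, put $L_\Gamma=(A+B)|_\Gamma$ and let $W_\Gamma$ be the image of $H^0(X_0,A+B)$. By the Koszul complex, its dimension $w'$ does not depend on $j$.

Let $\Omega\subset\ZZ/m$ have $w-6$ elements. Given indices $i,j,l$, call $t\in\Omega$ \emph{exceptional} if $[t-i-j]$ meets, or is joined to, one of $[i]$, $[j]$, $[l]$, or $[t'-i-j]$ with $t'\in\Omega\setminus\{t\}$. We fix $\Omega$ so that \emph{for all $i,j,l$ fewer than $400$ elements are exceptional}.

A random $\Omega$ has this property. Indeed, expose its elements in any order. Each new interval meets or is joined to $[i],[j],[l]$ or an earlier interval with probability $O(n^2m^{-0.04})=O(m^{-0.02})$. If $400$ elements are exceptional, this happens at least $200$ times for some order. The probability of that is $O(m^{-4})$, and there are $m^3$ triples $i,j,l$. The numbering and $\Omega$ are fixed before the seeds are drawn.

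\subsection{The multiplicities}
Call $\Gamma_{j,j+1}$ and $\Gamma_{j\infty}$ \emph{special} curves, and the others \emph{ordinary}. The $i$--th \emph{row} is the sequence $\Gamma_{i,i+2},\dots,\Gamma_{i,i+m/2}$, where each curve $\Gamma_{i,i+m/2}$ is kept in only one of its two rows. Choose a common point of any two consecutive curves of a row, and a common point of $\Gamma_{i,i+3}$ and $\Gamma_{i+1,i+3}$ for each $i\neq0$. We call these points \emph{links}. Each lies on two ordinary curves and one special curve, and they connect the ordinary curves into a tree. For $\Gamma$ ordinary, let $U_\Gamma$ be the sum of its links, so that $1\leq\deg U_\Gamma\leq3$.

We set $\mu=2$ at the quadruple points, and at one point of each of the following intersections:
\begin{enumerate}
\item[(I)] $S_i\cap S_j\cap S_l$, if $i+j+l\in\Omega$, the indices are distinct, no two are consecutive, and they are not pairwise joined;
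\item[(II)] $S_j\cap S_{j+1}\cap S_{j+s}$, for $4\leq s\leq w+3$;
\item[(III)] $S_i\cap S_j\cap S_\infty$, for the edges $ij$ of a $w'$--regular graph on $\ZZ/m$ whose edges have bounded length, at least $2$.
\end{enumerate}
For (III) take a circulant graph, together with a perfect matching if $w'$ is odd. By Proposition \ref{prop:arr}(b), these points and the links are triple points, and they lie in distinct triple intersections.

For $\Gamma$ special, let $D_\Gamma$ be the sum of its $\dim W_\Gamma$ points of type (II) or (III). For $\Gamma$ ordinary, add up its points of types (I) and (II), twice its point of type (III), and its quadruple point on $S_\infty$, if these exist. The degree is at most $(w-6)+2+2+1=w-1$. We add further distinct points of $\Gamma\cap S_\infty$ to obtain a divisor $D_\Gamma$ with
$$\deg D_\Gamma=w+\deg U_\Gamma-1 .$$
For the last point we keep two candidates $x_\Gamma,x'_\Gamma$, and decide between them by tossing a fair coin. The coins are independent of each other and of the arrangement.

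We set $\mu=1$ at the added points, and $\mu=0$ at the remaining triple points on $S_\infty$. Off $S_\infty$, we set $\mu=0$ at the links and $\mu=1$ at the remaining triple points.

Fix $i,j,l$, and an ordinary curve $\Gamma=\Gamma_{i'j'}$ with $i',j'$ within distance $n$ of $i,j$. Each non--exceptional $t$ gives a point of type (I) on $\Gamma$, cut by $S_{t-i'-j'}$. We call these points \emph{free}. Their number $r$ exceeds $2g$, and the rest $D^0_\Gamma$ of $D_\Gamma$ has degree less than $410$. By Lemma \ref{lem:spread}(i), they are spread in $\Gamma^r$ given the basis and the supports of all other surfaces with index in $[i]$, $[j]$, $[l]$ or some $[t-i-j]$.

\subsection{The linear conditions}

\begin{lemma}\label{lem:lin}
With probability tending to $1$, the following holds for all values of the coins.
\begin{enumerate}
\item[(i)] For $\Gamma$ ordinary, $|L_\Gamma+U_\Gamma-D_\Gamma|$ consists of one divisor, which is reduced and contains no vertex.
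\item[(ii)] For $\Gamma$ special, $D_\Gamma$ imposes independent conditions on $W_\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\Gamma=\Gamma_{ij}$ and fix $l$. The system $|L_\Gamma+U_\Gamma-D^0_\Gamma|$ is very ample of dimension $r$. The free points determine a spread member of it, because a general hyperplane is spanned by its points on the curve. Almost surely this member is reduced and avoids $S_l$ and $S_\infty$. Now let $l$ vary.

(ii) The points are cut by surfaces with nearby indices, hence with disjoint supports. So they are jointly spread on $\Gamma$.
\end{proof}

For $G\in H^0(X_0,\cL)$ and $\Gamma=\Gamma_{ij}$, where $j=\infty$ is allowed, put
$$f_\Gamma=\Big(G\Big/\prod_{l\neq i,j,\infty}\ell_l\Big)\Big|_\Gamma .$$
This is a rational section of $L_\Gamma$.

\begin{lemma}\label{lem:G1}
Under the conclusions of Lemma \ref{lem:lin}, for each value of the coins there is a section $G$ satisfying {\rm(G1)}. It satisfies {\rm(G2)} on the ordinary curves.
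\end{lemma}

\begin{proof}
Let $J_s$ be the ideal generated by the products of $m-s$ distinct $\ell_i$, with $i\in\ZZ/m$. Then $J_2$ equals $\fm_v$ at points on exactly three of these surfaces, $\fm_v^2$ at points on four, and $\cO$ elsewhere. As in \eqref{eq:IZ}, $J_1$ is the ideal of the union of their double curves. The filtration $J_0\subset J_1\subset J_2$, tensored with $\cL$, has quotients
$$B,\qquad\textstyle\bigoplus_i\cO_{S_i}(A+B),\qquad\bigoplus_{\{i,j\}\subset\ZZ/m}L_{\Gamma_{ij}},$$
and these have no $H^1$. So a section of $\cL$ can be built in three stages. We prescribe it modulo $J_2$. We then add an arbitrary element of $W_\Gamma$ to $f_\Gamma$ for each $\Gamma\not\subset S_\infty$. Finally we do the same for each $\Gamma\subset S_\infty$. The remaining ambiguity is $H^0(\cL\otimes I_Z)$.

Let $e$ be the number of links. The sections which lie in $J_2$ off the links form, modulo $H^0(\cL\otimes I_Z)$, a space of dimension $e+\sum\dim W_\Gamma$. On it, the remaining conditions in (G1) say that each $f_\Gamma$ vanishes on $D_\Gamma$. There are $e+1$ ordinary curves, so their number is
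$$\textstyle\sum\deg D_\Gamma=\sum\dim W_\Gamma+2e-(e+1).$$
It thus suffices to show that the solutions form a line. By Lemma \ref{lem:lin}(i), each ordinary $f_\Gamma$ is determined up to a scalar, and if it is non--zero it has a pole at each link. Since the links form a tree, exactly one scalar is left. By Lemma \ref{lem:lin}(ii), the sections on the curves $\Gamma_{j,j+1}$, and then on the curves $\Gamma_{j\infty}$, are uniquely determined. The last assertion follows from Lemma \ref{lem:lin}(i).
\end{proof}

We normalize $G$ by its value at the link between $\Gamma_{0,2}$ and $\Gamma_{0,3}$. On a special curve we regard $f_\Gamma$ as a rational section of $L_\Gamma-D_\Gamma$. Then (G2) holds if these sections vanish at no vertex and have no multiple zero. We obtain this, and (G3), from the coins.

\subsection{The effect of the coins}
Let $\Gamma_{ij}$ be in row $i$, with more than $2n$ curves before it. Its \emph{control} is the set of coins of the $n$ preceding curves. Changing these coins alters $G$ on those $n$ curves, multiplies it by a scalar $\lambda$ on $\Gamma_{ij}$ and the rest of the row, and leaves it unchanged on all other ordinary curves.

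\begin{lemma}\label{lem:control}
Fix an integer $C_0$. With probability tending to $1$, the arrangement is such that the scalar $\lambda$ of each control takes any given value with probability at most $1/\binom n{C_0}$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be one of the $n$ curves, with links $P,P'$ and candidates $x,x'$. Turning its coin multiplies $\lambda$ by a number $\rho_\Gamma$. Let $v_1,\dots,v_r$ be the free points of $\Gamma$ for the indices $i,j,j$. Take $D^0_\Gamma$ for the candidate $x$, and put $L'=L_\Gamma+U_\Gamma-D^0_\Gamma+x$, so that $h^0(L')=r+2$. Let $\Delta(x,P)$ be the determinant of evaluation of $H^0(L')$ at $v_1,\dots,v_r,x,P$. Then
$$\rho_\Gamma=\frac{\Delta(x,P)\,\Delta(x',P')}{\Delta(x,P')\,\Delta(x',P)} .$$

We claim that this non--zero rational function of the $v_i$ is not constant. For distinct points, $\Delta(x,P)=0$ if and only if $L'-\sum v_i-x-P$ lies on the theta divisor in $\operatorname{Pic}^{g-1}(\Gamma)$. Since $r>2g$, the class of $\sum v_i$ is arbitrary. The theta divisor is irreducible and no non--zero translation preserves it. So we can make $\Delta(x,P)$ vanish while the denominator does not, which proves the claim.

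Distinct curves of the control have their free points on distinct surfaces. So we may assume that no product of between $1$ and $2C_0$ factors $\rho_\Gamma^{\pm1}$, from distinct curves, equals $1$. Then two outcomes of the coins with the same $\lambda$ differ in more than $2C_0$ places. The Hamming balls of radius $C_0$ around them are disjoint, and the bound follows.
\end{proof}

Call $\Gamma_{ij}$ a \emph{terminal curve} of $j$ if $i=j-m/2+s$ with $2\leq s\leq n$. It lies near the end of row $i$, and it is linked to no other ordinary curve of $S_j$. Let $\Gamma$ be $\Gamma_{j,j+1}$ or $\Gamma_{j\infty}$. By the proof of Lemma \ref{lem:G1}, $f_\Gamma$ is a linear function, independent of the coins, of the restriction of $G$ to the ordinary curves of $S_j$.

Let $\Psi_i(f)$ be the contribution of a section $f$ of $L_{\Gamma_{ij}}+U_{\Gamma_{ij}}$ on a terminal curve. It is computed from any section of $\cL$ which induces $f$, vanishes on the other ordinary curves of $S_j$, and satisfies the conditions on the three special curves of $S_j$. On $S_j$ this section is divisible by all $\ell_l$ with $l\neq i,j,j\pm1,\infty$. So $\Psi_i$ depends only on $S_\infty$ and the surfaces with index in $[i]\cup[j]$, and $\Psi_i(f)$ has boundedly many poles. Put $f_i=\Psi_i(f_{\Gamma_{ij}})$.

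\begin{lemma}\label{lem:bpf}
With probability tending to $1$, for all values of the coins and all special curves $\Gamma$, any $g+1$ of the rational sections $f_i$ of $L_\Gamma-D_\Gamma$ have no common zero.
\end{lemma}

\begin{proof}
If $\Gamma=\Gamma_{j,j+1}$, then $f_i$ has just one pole, a simple one at the link $P_i\in\Gamma\cap\Gamma_{ij}$. Hence $g+1$ of them form a basis of $H^0(L_\Gamma-D_\Gamma+\sum P_i)$. This bundle has degree $2g$, so it has no base point.

Let $\Gamma=\Gamma_{j\infty}$, and take two terminal curves $\Gamma_{ij},\Gamma_{i'j}$, with free points for the indices $i,j,j$. Put $D^0=D^0_{\Gamma_{ij}}$, a reduced divisor. We claim that, for each $z\in\Gamma$, the vanishing of $\Psi_i(f)$ at $z$ is a non--trivial linear condition on $f\in H^0(L_{\Gamma_{ij}}+U_{\Gamma_{ij}}-D^0)$.

The system $W_\Gamma$ has no base point. By Lemma \ref{lem:lin}(ii), there is a section $s$ of $A+B$ with $s(z)\neq0$ which vanishes at all points of $D_\Gamma$ but one, say $v$. Choose $s'\in E$ vanishing on $D^0\cup\{v\}$, whose order on $\Gamma$ at $z$ is $1$ if $z\in D^0\cup\{v\}$, and $0$ otherwise. The section $ss'\prod_{l\neq i,j,\infty}\ell_l$ of $\cL$ shows that $\Psi_i(ss')=ss'/\ell_i$. Since $D^0\subset S_i$, this has no zero at $z$ as a section of $L_\Gamma-D_\Gamma$. The claim follows, and it holds for $i'$ too.

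The free points make $f_{\Gamma_{ij}}$ spread, up to a scalar, in the space of the claim. So almost surely $f_i\neq0$, and then it has boundedly many zeros. The free points of $\Gamma_{i'j}$ almost surely make $f_{i'}$ avoid them.
\end{proof}

\begin{proposition}\label{prop:G}
For a suitable constant $C$ and all large even $m$, there is a rigid, non--liftable arrangement on $X_0$ with an admissible section.
\end{proposition}

\begin{proof}
Fix an arrangement for which Proposition \ref{prop:arr} and the lemmas of this section hold, and put $\kappa=1/\binom n{C_0}$. We use the Schwartz--Zippel inequality, which follows by induction on the number of variables: if independent variables take each value with probability at most $\kappa$, a non--zero polynomial of degree $D$ in them vanishes with probability at most $D\kappa$.

\emph{Special curves.} For a special curve $\Gamma$ choose $g+1$ terminal curves, and condition on all coins outside their controls. Then $f_\Gamma=f^0+\sum\lambda_if_i$, with $f^0$ and the $f_i$ fixed and the $\lambda_i$ independent. By Lemma \ref{lem:bpf}, for general $\lambda_i$ this vanishes at no vertex. It has no multiple zero by Bertini's theorem, which applies because $\deg\cL|_\Gamma=O(m)<p$. There are $O(m)$ vertices on $\Gamma$, and multiple zeros are described by equations of degree $O(m)$ on $\Gamma\times\mathbb A^{g+1}$. By B\'ezout's inequality, the bad values of $(\lambda_i)$ lie on a hypersurface of degree at most $m^{c}$, with $c\geq2$ independent of $C_0$ and $C$.

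\emph{Quadruple points off $S_\infty$.} By Proposition \ref{prop:arr}(b), the four indices are more than $20n$ apart. So the six curves are ordinary and have disjoint controls. Condition on the other coins. The six coefficients $q_{ij}$ are non--zero constants times monomials in the six scalars, with a unitriangular matrix of exponents. Thus $\mathcal D(Q)$ is a non--zero polynomial of bounded degree in these scalars.

\emph{Quadruple points on $S_\infty$.} Let $j_1,j_2,j_3$ be the other indices. We first treat the three ordinary curves as above. Except with probability $O(\kappa)$, the polynomial $\mathcal D$ remains non--zero in the other three coefficients. For each $j_s$ choose $g+1$ terminal curves, in rows different from $j_1,j_2,j_3$. Their controls change only curves $\Gamma_{ij}$ with $i\neq j_1,j_2,j_3$ and $j$ within distance $n$ of $j_s$. So they do not affect the other five coefficients. By Lemma \ref{lem:bpf}, the coefficient belonging to $\Gamma_{j_s\infty}$ is a non--constant affine function of their scalars. Hence $\mathcal D(Q)=0$ has probability $O(\kappa)$.

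There are $2m$ special curves and $O(m^3)$ vertices. So (G2) or (G3) fails with probability $O(m^{c+1}\kappa)$, which tends to $0$ if we take $C_0>100(c+1)$. With this $C_0$, the number of almost sure events used in Sections \ref{sec:arr} and \ref{sec:G} is $O(m^5+m^2n^{2C_0})$. We take $C=C_0+6$.
\end{proof}

\section{Applications}\label{sec:appl}

\subsection{Severi varieties}
If $S=\{F=0\}\in|dL|$ has set of nodes $\mathfrak Z$ and no other singularity, the tangent space to the Severi variety at $[S]$ is $H^0(dL\otimes I_{\mathfrak Z})/\langle F\rangle$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The upper bound is the usual count of trivial deformations. The first order differential operators on $dL$ form a space of dimension $\gamma+1$, an extension of the vector fields preserving $L$ by the scalars. Each of them sends $F$ to $H^0(dL\otimes I_{\mathfrak Z})$. If one kills $F$, its symbol $\theta$ is tangent to $S$. For large $d$ the nodal surface $S$ has ample canonical bundle, hence a finite automorphism group and no vector fields. So $\theta\in H^0(T_X(-dL))=0$, and the operator is zero. Therefore $h^0(dL\otimes I_{\mathfrak Z})\geq\gamma+1$, and $\delta\leq\dim|dL|-\gamma$ on a regular component.

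Conversely, Proposition \ref{prop:G} and Theorem \ref{thm:def} give a nodal surface with at least $\dim|dL|-\gamma$ nodes, imposing independent conditions, over a field containing $\mathfrak o$. The locus of such surfaces is constructible and defined over the fraction field of $\mathfrak o$. Being non--empty, it has a complex point. By the first part, the number of nodes is exactly $\dim|dL|-\gamma$. Their critical values are part of a system of local coordinates on $|dL|$, so any subset of the nodes can be smoothed while the others are kept. This gives a regular component for every smaller $\delta$.
\end{proof}

In particular, for large multiples of an ample line bundle on a threefold, the problem of \cite[\S7.2]{GLS} has a positive answer exactly when $\gamma=0$.

\subsection{The case of $\PP^3$}
Here $\gamma=15$.

\begin{corollary}\label{cor:P3}
For all large $d$, the Severi variety $V^{\PP^3,|\cO_{\PP^3}(d)|}_\delta$ has a regular component if and only if $0\leq\delta\leq\binom{d+3}3-16$.
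\end{corollary}

For the largest $\delta$ a regular component has dimension $15$, so it contains a dense orbit of $\operatorname{PGL}_4$. Its general member is a nodal surface whose small equisingular deformations in $\PP^3$ are all projectively trivial.

\begin{remark}
A restriction on $d$ is necessary. For $d=4,5,6$ the bound in Corollary \ref{cor:P3} equals $19$, $40$, $68$, whereas the maximal numbers of nodes are known to be $16$, $31$, $65$. Our proof does not identify the first degree from which the corollary holds.
\end{remark}

\subsection{Complete intersections in $\PP^4$}
A smooth hypersurface of degree $h$ in $\PP^4$ has $\gamma=10$ if $h=2$, and $\gamma=0$ if $h\geq3$.

\begin{corollary}
Let $X\subset\PP^4$ be any smooth hypersurface of degree $h\geq2$. For all large $d$, the Severi variety $V^{X,|\cO_X(d)|}_\delta$ has a regular component if and only if
$$0\leq\delta\leq\binom{d+4}4-\binom{d-h+4}4-\begin{cases}11&\text{if }h=2,\\ 1&\text{if }h\geq3.\end{cases}$$
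\end{corollary}

The bound grows like $hd^3/6$, while that of \cite[Theorem 4.9]{CG} is quadratic in $d$. In both corollaries $H^1(\cO_X)=H^2(\cO_X)=H^1(\cO_X(d))=0$. So regularity is equivalent here to the vanishing of $H^1(S,\cO_S(d)\otimes I_{\mathfrak Z})$, which is the form in which it is defined in \cite[\S4.1]{CG}.

\end{document}
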